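\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage[colorlinks,linkcolor={blue},citecolor={blue}]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\g}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\W}{\mathscr{W}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[A Fefferman--Stein theorem for the Gaussian measure]{Balayage, circles and a dimension-free Fefferman--Stein theorem for the Gaussian measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterise the integrable functions whose Gaussian Riesz transform is integrable by a non-tangential maximal function, by a conical square function, by atoms and by a pointwise inequality. The constants are independent of the dimension, and the theorem holds on Wiener space. We also show that maximal functions over admissible cones do not control the Riesz transform in $L^1$.
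\end{abstract}

\maketitle

\section{Introduction}

The euclidean Hardy space $H^1$ owes its usefulness to the fact that it can be recognised in several ways. By the theorems of Stein and Weiss \cite{SW}, Fefferman and Stein \cite{FS}, and their atomic complement \cite{CW}, a function and its Riesz transforms are integrable precisely when a non-tangential maximal function is integrable, when a conical square function is integrable, or when the function is a sum of atoms. The proofs use the doubling property of Lebesgue measure, Whitney coverings, and the subharmonicity of $|\nabla U|^{(n-1)/n}$ for harmonic $U$ on $\R^{n+1}_+$.

None of these tools is available globally for the standard Gaussian measure $\g$ and the Ornstein--Uhlenbeck operator $L=-\Delta+x\cdot\nabla$. Mauceri and Meda \cite{MM} built an atomic Hardy space on admissible balls, on which $\g$ is doubling. The Riesz transform $R=\nabla L^{-1/2}$ maps this space into $L^1(\g)$ only in dimension one \cite{MMS}. Maas, van Neerven and Portal \cite{MNP1,MNP2} developed Whitney coverings and tent spaces in the admissible region, and Portal \cite{Po} used them to define a space $h^1(\g)$ by maximal and square functions. That paper states that $R$ maps $h^1(\g)$ into $L^1(\g)$, but Theorem \ref{thm:counter} below gives a counterexample. Bruno \cite{Br} found a smaller atomic space on which $R$ is bounded. These works do not identify the functions $f\in L^1(\g)$ with $Rf\in L^1(\g)$. Their constants also depend on the dimension, unlike those in Meyer's inequalities $\|\nabla u\|_p\eqsim\|L^{1/2}u\|_p$, $1<p<\infty$ \cite{Me,Pi}.

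This paper identifies that space, in finite and in infinite dimension. Writing $f=L^{1/2}u$, we prove that
\begin{equation}\label{eq:intro}
\begin{aligned}
\|f\|_1+\|Rf\|_1
&\eqsim \iint \big\|\partial_\theta u(x\cos\theta+z\sin\theta)\big\|_{H^1(\T)}\,d\g(x)\,d\g(z)\\
&\eqsim \inf\big\{\|g\|_1:\ |u(x)-u(y)|\le |x-y|\,(g(x)+g(y))\big\}
\end{aligned}
\end{equation}
with absolute constants (Theorem \ref{thm:main}). The first line gives the characterisations by a maximal function and a square function. The cones lie in the discs bounded by the circles $\theta\mapsto x\cos\theta+z\sin\theta$, which Pisier \cite{Pi} used to deduce Meyer's inequalities from the boundedness of the Hilbert transform. Thus Pisier's transference can be reversed at $p=1$. The second line describes the space in purely metric terms. We also obtain an atomic decomposition, an interpolation theorem, and the dimension-free inequality
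$$\Big\|\sup_{t>0}|e^{-tL^{1/2}}f|\Big\|_1\lesssim\|f\|_1+\|Rf\|_1,$$
whose converse fails in every dimension.

The pointwise condition in \eqref{eq:intro} is due to Haj{\l}asz \cite{Ha}. For Lebesgue measure, Koskela and Saksman \cite{KS} showed that it describes the Hardy--Sobolev space, with constants depending on $n$. For Gaussian measures, Ambrosio, Bru\`e and Trevisan \cite{ABT} obtained it in $L^p$ with $p>1$. On non-doubling manifolds with bounded geometry and a spectral gap, the Hardy space of the Riesz transform was identified by local methods in \cite{MMVV}, where it is also shown that it can differ from the spaces defined by maximal functions.

The main step of our proof is Theorem \ref{thm:dec}, in which a cubic inequality for $R$ takes the place of subharmonicity. We combine it with partial balayage, an idea taken from the dimension-free weak type $(1,1)$ estimate of Ouyang, Spector and Stockdale \cite{OSS}; see \cite{GM} for the Gaussian case. A weak type estimate needs a single balayage. Here the balayage is iterated through all heights, and the mass lost by cancellation between the positive and negative parts pays for the errors.

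\section{Balayage and Riesz transforms}\label{sec:bal}

Let $1\le n\le\infty$. The space $\R^\infty$ has the product topology, and $\g$ is the product of $n$ standard Gaussian measures. We write $|x|\in[0,\infty]$ for the $\ell^2$-norm, $H=\{x:|x|<\infty\}$, $L^p=L^p(\g)$ and $\bar f=\int f\,d\g$. Functions are real-valued and Borel. The constants implied by $\lesssim$ and $\eqsim$ are absolute unless a subscript indicates otherwise.

The Ornstein--Uhlenbeck and Poisson semigroups are
$$T_sf(x)=\int f\big(e^{-s}x+\sqrt{1-e^{-2s}}\,z\big)\,d\g(z),\qquad P_t=\int_0^\infty \eta_t(s)\,T_s\,ds,$$
where $\eta_t(s)=(4\pi)^{-1/2}\,t\,s^{-3/2}e^{-t^2/4s}$. Differentiating $\eta_t$ shows that $t\mapsto P_tf$ is $C^1$ on $(0,\infty)$ in $L^p$ for $1\le p\le\infty$, with $\|\partial_tP_tf\|_p\lesssim t^{-1}\|f\|_p$. We denote by $-\La=-L^{1/2}$ the generator of $(P_t)$ on $L^1$ and by $D(\La)$ its domain. The Gaussian Sobolev space $W^{1,p}$ is the closure of the smooth cylindrical functions. We use the following standard facts (see \cite[Chapter 5]{Bo}).
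\begin{enumerate}
\item[(F1)] The domain of $\La$ in $L^2$ is $W^{1,2}$, and the spectrum of $\La$ on the orthogonal complement of the constants lies in $[1,\infty)$. For $u\in W^{1,2}$ we have $\|u-\bar u\|_2\le\|\La u\|_2=\|\nabla u\|_2$.
\item[(F2)] For $u\in W^{1,1}$ we have $\nabla T_su=e^{-s}T_s\nabla u$, and hence $|\nabla P_tu|\le P_t|\nabla u|$.
\item[(F3)] The chain rule holds in $W^{1,p}$, composition with a $1$-Lipschitz function does not increase $|\nabla u|$, and $\nabla u=0$ almost everywhere on $\{u=0\}$.
\item[(F4)] The Riesz transform $Rf=\nabla\La^{-1}(f-\bar f)$ satisfies $\|Rf\|_p\lesssim_p\|f\|_p$ for $1<p<\infty$ \cite{Me,Pi}.
\end{enumerate}
By (F1) we have $\|Rf\|_2^2=\|f\|_2^2-\bar f^{\,2}$. By (F3), for $f_1,f_2\in L^2$ and $w\in W^{1,2}$,
\begin{equation}\label{eq:local}
f_1-f_2=\La w\quad\Longrightarrow\quad Rf_1=Rf_2\ \text{ almost everywhere on }\{w=0\}.
\end{equation}

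\begin{definition}
The \emph{size} of a function $a\in W^{1,2}$ is
$$[a]:=\g(\{a\neq0\})^{1/2}\,\|\nabla a\|_2 .$$
If $[a]\le1$, we call $\La a$ an \emph{atom}.
\end{definition}

No condition is imposed on the shape of the set $\{a\ne0\}$.

Our first lemma is a substitute for the identity $\int h\,\tilde h^2=\frac13\int h^3$ satisfied by the Hilbert transform $\tilde h$ on the line. What matters is that its constant is smaller than $1$.

\begin{lemma}[Cubic inequality]\label{lem:cubic}
If $0\le h\in L^\infty$, then
$$\int h\,|Rh|^2\,d\g\le\frac23\int h^3\,d\g.$$
If moreover $h\le\la$ with $\la>0$, then
\begin{equation}\label{eq:escape}
\int_{\{h<\la\}}|Rh|^2\,d\g\ge\frac13\|h\|_2^2-\bar h^2.
\end{equation}
\end{lemma}

\begin{proof}
Put $h_t=P_th$, $u_t=P_t\La^{-1}(h-\bar h)$ and $F_t=\nabla u_t$. For $t>0$ we have $\partial_th_t=-Lu_t$ in $L^\infty$ and $\partial_tF_t=-\nabla h_t$ in $L^2$. By (F2) and Jensen's inequality, $|F_{t+s}|^2\le P_s|F_t|^2$. Since $h_t\ge0$ and $P_s$ is symmetric,
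$$\int h_t|F_{t+s}|^2\,d\g\le\int h_{t+s}|F_t|^2\,d\g,\qquad s\ge0,$$
with equality at $s=0$. Differentiating at $s=0$ gives
$$\int(\partial_th_t)|F_t|^2\,d\g\ge\int h_t\,\partial_t|F_t|^2\,d\g.$$
The right-hand side equals
$$-\int\nabla(h_t^2)\cdot\nabla u_t\,d\g=-\int h_t^2\,Lu_t\,d\g=\frac13\frac{d}{dt}\int h_t^3\,d\g.$$
By the product rule, the function
$$t\mapsto\int h_t|F_t|^2\,d\g-\frac23\int h_t^3\,d\g$$
is therefore non-decreasing. It is continuous at $t=0$, and it tends to $-\frac23\bar h^3\le0$ as $t\to\infty$. This proves the first assertion.

If $h\le\la$, the left-hand side of \eqref{eq:escape} is at least
$$\int\Big(1-\frac h\la\Big)|Rh|^2\,d\g\ge\|h\|_2^2-\bar h^2-\frac{2}{3\la}\int h^3\,d\g\ge\frac13\|h\|_2^2-\bar h^2.\qedhere$$
\end{proof}

The next lemma is a version of the partial balayage used in \cite{OSS,GM}.

\begin{lemma}[Balayage]\label{lem:bal}
Let $0\le h\in L^\infty$ and $\la>\bar h$. There exists $0\le w\in W^{1,2}$ such that $\varphi:=h-\La w$ has the following properties:
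\begin{enumerate}
\item[\rm(i)] $0\le\varphi\le\la$ and $\bar\varphi=\bar h$;
\item[\rm(ii)] $\varphi=\la$ on $\{w>0\}$;
\item[\rm(iii)] $\varphi\ge h$ on $\{w=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\bar h>0$. On the $L^2$-domain of $\La^{1/2}$ consider the convex functional
$$\mathscr{J}(w)=\frac12\|\La^{1/2}w\|_2^2+\int(\la w^+-hw)\,d\g.$$
The integral is at least $\la(\bar w)^+-\bar h\bar w-\|h\|_2\|w-\bar w\|_2$. Since $0<\bar h<\la$, (F1) shows that $\mathscr{J}$ is coercive, so it has a minimiser $w$. The Markov property of $(P_t)$ and $h\ge0$ give $\mathscr{J}(w^+)\le\mathscr{J}(w)$, so we may take $w\ge0$.

The integral term is continuous on $L^2$, and the sum rule for subdifferentials applies. It shows that $w\in W^{1,2}$ and $\La w=h-\varphi$, where $\varphi(x)$ is a subgradient of $s\mapsto\la s^+$ at $w(x)$. This gives (i) and (ii). On $\{w=0\}$ we have $\La w=-\lim_{t\downarrow0}t^{-1}P_tw\le0$, which is (iii).
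\end{proof}

\begin{theorem}\label{thm:dec}
Let $u\in W^{1,2}$ and suppose that $\La u\in L^\infty$. Then $u$ is the sum of a constant and finitely many functions $a_j\in W^{1,2}$ with
$$\sum_j[a_j]\lesssim\|\La u\|_1+\|\nabla u\|_1.$$
\end{theorem}

\begin{proof}
Put $f=\La u$, so that $\bar f=0$ and $Rf=\nabla u$. By homogeneity we may assume that $\|f\|_1+\|Rf\|_1\le1$. Let $M\ge2$ be an absolute constant, to be chosen below. Put $\la_j=M^j$, and fix $J\ge1$ with $\|f\|_\infty\le\la_J$.

We construct functions $0\le\varphi_j,\psi_j\le\la_j$ for $j=J,J-1,\dots,0$, starting from $\varphi_J=f^+$, $\psi_J=f^-$ and $v_J=w_J=0$. Given $\varphi_j$ and $\psi_j$, let
$$h_j=\varphi_j-\psi_j,\qquad\omega_j=\min\{\varphi_j,\psi_j\},\qquad\delta_j=\int\omega_j\,d\g,$$
so that $\varphi_j=h_j^++\omega_j$ and $\psi_j=h_j^-+\omega_j$. If $j\ge1$, apply Lemma \ref{lem:bal} at height $\la_{j-1}$ to $h_j^+$ and to $h_j^-$. This gives
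$$\varphi_{j-1}=h_j^+-\La v_{j-1},\qquad\psi_{j-1}=h_j^--\La w_{j-1}.$$
The lemma is applicable because the means $\bar\varphi_j=\bar\psi_j$ start at $\frac12\|f\|_1\le\frac12$ and drop by $\delta_j$ at each step. For the same reason,
\begin{equation}\label{eq:delta}
\sum_{j=0}^J\delta_j\le\frac12.
\end{equation}
Put $A_j=\{v_j>0\}$, $B_j=\{w_j>0\}$ and
$$\nu_j=\la_j^{-1}\big(\|\varphi_j\|_2^2+\|\psi_j\|_2^2\big).$$
Then $\nu_0\le1$. Since $\varphi_j=\la_j$ on $A_j$ and $\psi_j=\la_j$ on $B_j$, we have
\begin{equation}\label{eq:sets}
\g(A_j\cup B_j)\le\nu_j/\la_j,\qquad\g(A_j\cap B_j)\le\delta_j/\la_j.
\end{equation}
Moreover $f-h_j=\La\sum_{i\ge j}(v_i-w_i)$. By \eqref{eq:local}, it follows that
\begin{equation}\label{eq:agree}
Rh_j=Rf\quad\text{outside }E_j:=\bigcup_{i\ge j}(A_i\cup B_i).
\end{equation}

We claim that $\sum_j\nu_j\lesssim1$ for a suitable choice of $M$. Fix $1\le j\le J$ and consider the exceptional set
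$$Z=E_{j+1}\cup(A_{j-1}\cap B_{j-1})\cup\{\omega_j\ge\la_j/2\}\cup\{|Rf|>\la_j\},$$
where $E_{J+1}=\emptyset$. By \eqref{eq:sets},
\begin{equation}\label{eq:Z}
\la_j\,\g(Z)\le\sum_{i>j}M^{j-i}\nu_i+M\delta_{j-1}+2\delta_j+\la_j^{-1}\int\min\{|Rf|,\la_j\}^2\,d\g.
\end{equation}
Let $x\notin Z\cup A_j$; null sets are ignored. If $x\notin A_{j-1}$, then \eqref{eq:local} gives, at $x$,
$$R\varphi_j=Rh_j^++R\omega_j=R\varphi_{j-1}+R\omega_j.$$
If $x\in A_{j-1}$, then $x\notin B_{j-1}$. Lemma \ref{lem:bal}(iii) gives $h_j^-(x)\le\la_{j-1}\le\la_j/2$. Hence $\psi_j(x)<\la_j$, and so $x\notin B_j$. Thus $x\notin E_j$, and \eqref{eq:agree} and \eqref{eq:local} give, at $x$,
$$R\varphi_j=Rh_j+R\psi_j=Rf+R\psi_{j-1}+R\omega_j.$$
In both cases
$$|R\varphi_j|\le\min\{|Rf|,\la_j\}+|R\varphi_{j-1}|+|R\psi_{j-1}|+|R\omega_j|.$$
As $R$ is a contraction on $L^2$ and $\|\omega_j\|_2^2\le\la_j\delta_j$, we obtain
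\begin{equation}\label{eq:good}
\int_{\complement(Z\cup A_j)}|R\varphi_j|^2\,d\g\le4\Big(\int\min\{|Rf|,\la_j\}^2\,d\g+\la_{j-1}\nu_{j-1}+\la_j\delta_j\Big).
\end{equation}
On $Z$ we use (F4) with $p=4$ and the bound $\|\varphi_j\|_4^2\le\la_j\|\varphi_j\|_2$. With an absolute constant $C$,
\begin{equation}\label{eq:bad}
\int_Z|R\varphi_j|^2\,d\g\le\g(Z)^{1/2}\|R\varphi_j\|_4^2\le\frac16\|\varphi_j\|_2^2+C\la_j^2\,\g(Z).
\end{equation}
On the other hand, $\{\varphi_j<\la_j\}\subseteq\complement A_j$, so \eqref{eq:escape} yields
$$\frac13\|\varphi_j\|_2^2\le\frac14+\int_{\complement A_j}|R\varphi_j|^2\,d\g.$$
Insert \eqref{eq:good} and \eqref{eq:bad}, absorb the term $\frac16\|\varphi_j\|_2^2$, and use \eqref{eq:Z}. The same argument applies to $\psi_j$. The outcome is
$$\nu_j\le C_0\Big(\frac1{\la_j}+\frac1{\la_j}\int\min\{|Rf|,\la_j\}^2\,d\g+\delta_j+M\delta_{j-1}+\frac{\nu_{j-1}}M+\sum_{i>j}M^{j-i}\nu_i\Big),$$
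where $C_0\ge1$ is absolute and does not depend on $M$.

Now sum over $1\le j\le J$. We have $\sum_j\la_j^{-1}\min\{s,\la_j\}^2\le4s$ for $s\ge0$. Together with \eqref{eq:delta} and $\nu_0\le1$, this gives
$$\sum_{j=0}^J\nu_j\le1+C_0(6+M)+\frac{3C_0}M\sum_{j=0}^J\nu_j.$$
The choice $M=6C_0$ proves the claim.

Finally let $a_j=v_j-w_j$ for $0\le j<J$, and let $a_{-1}=\La^{-1}h_0$; note that $\bar h_0=0$. Then $\La a_j=h_{j+1}-h_j$ for $j\ge0$, so $u-\sum_ja_j$ is constant. Since $|h_0|\le1$, we have $[a_{-1}]\le1$. For $j\ge0$, \eqref{eq:sets} and $\|h_j\|_2^2\le\la_j\nu_j$ give
$$[a_j]\le(\nu_j/\la_j)^{1/2}\big(\|h_j\|_2+\|h_{j+1}\|_2\big)\le\nu_j+(M\nu_j\nu_{j+1})^{1/2}.$$
The theorem follows from the claim.
\end{proof}

\section{Gaussian Hardy spaces}

We continue to allow $1\le n\le\infty$. The Hardy space is the natural domain of $R=\nabla\La^{-1}$ in $L^1$.

\begin{definition}
Let $\W=W^{1,1}\cap D(\La)$, with the seminorm $\|u\|_\W=\|\nabla u\|_1+\|\La u\|_1$. The \emph{Gaussian Hardy space} $H^1_R(\g)$ consists of all $f\in L^1$ such that $f-\bar f=\La u$ for some $u\in\W$. We put
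$$Rf=\nabla u,\qquad\|f\|_{H^1_R}=\|f\|_1+\|Rf\|_1.$$
\end{definition}

The function $u$ is unique up to a constant, and $\|f\|_{H^1_R}\eqsim|\bar f|+\|u\|_\W$.

\begin{lemma}\label{lem:atom}
Let $a\in W^{1,2}$, $E=\{a\ne0\}$ and
$$a^\flat=(4\pi)^{-1/2}\int_0^\infty s^{-3/2}\,T_s|a|\,ds.$$
Then $\int_{\complement E}a^\flat\,d\g\le[a]$ and $\|a\|_\W\le3[a]$.
\end{lemma}

\begin{proof}
As $t\downarrow0$, the functions $t^{-1}P_t|a|$ increase to $a^\flat$. Since $P_t$ preserves integrals, (F1) and (F3) give
$$\int_{\complement E}P_t|a|\,d\g=\int_E\big(|a|-P_t|a|\big)\,d\g\le t\,\g(E)^{1/2}\big\|\La|a|\big\|_2\le t\,[a].$$
This proves the first estimate. Outside $E$ we have $|\La a|\le a^\flat$ and $\nabla a=0$. On $E$ we apply the Cauchy--Schwarz inequality to $\La a$ and to $\nabla a$.
\end{proof}

We now define the maximal function and the square function. Let $\T=\R/2\pi\mathbb Z$, with normalised measure. For $U\in L^1(\T)$, let $V$ be the angular derivative of the Poisson integral of $U$ in the unit disc. Let $\Gamma(\phi)$ be the interior of the convex hull of $e^{i\phi}$ and the disc $\{|\zeta|<\frac12\}$, and put
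$$NU(\phi)=\sup_{\Gamma(\phi)}|V|,\qquad SU(\phi)=\Big(\int_{\Gamma(\phi)}|\nabla V|^2\Big)^{1/2}.$$
The classical theory of $H^1(\T)$ \cite{BGS,FS,CW} states that
\begin{equation}\label{eq:classical}
\|NU\|_{L^1(\T)}\eqsim\|SU\|_{L^1(\T)}\eqsim\inf\sum_i|I_i|^{1/2}\|\alpha_i\|_{L^2(\T)}.
\end{equation}
The infimum is taken over all representations $U'=\sum_i\alpha_i$ of the distributional derivative in which $\alpha_i$ has mean zero and is supported in an arc $I_i$. If one of the three quantities is finite, then so are the others, and $U$ has an absolutely continuous representative.

For $x,z\in\R^n$ write
$$x_\theta=x\cos\theta+z\sin\theta,\qquad z_\theta=-x\sin\theta+z\cos\theta,\qquad u_{x,z}(\theta)=u(x_\theta).$$
The rotation $(x,z)\mapsto(x_\theta,z_\theta)$ preserves $\g\otimes\g$. Hence, for $u\in L^1$, the function $u_{x,z}$ belongs to $L^1(\T)$ for almost all $(x,z)$.

\begin{definition}
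The \emph{non-tangential maximal function} and the \emph{conical square function} of $u\in L^1$ are
$$\cN u(x)=\int Nu_{x,z}(0)\,d\g(z),\qquad\cS u(x)=\int Su_{x,z}(0)\,d\g(z).$$
A function $g:\R^n\to[0,\infty]$ is a \emph{pointwise gradient} of $u$ if
$$|u(x)-u(y)|\le|x-y|\,(g(x)+g(y))\quad\text{whenever }0<|x-y|<\infty.$$
\end{definition}

Since $g$ may be infinite on a null set, the existence of an integrable pointwise gradient does not depend on the representative of $u$. By rotation invariance,
\begin{equation}\label{eq:rot}
\|\cN u\|_1=\iint\|Nu_{x,z}\|_{L^1(\T)}\,d\g(x)\,d\g(z),
\end{equation}
and likewise for $\cS$.

\begin{theorem}[Fefferman--Stein theorem]\label{thm:main}
Let $1\le n\le\infty$ and $u\in L^1(\g)$. The following assertions are equivalent:
\begin{enumerate}
\item[\rm(i)] $u\in\W$, that is, $u=L^{-1/2}f+c$ with $f\in H^1_R(\g)$, $\bar f=0$ and $c\in\R$;
\item[\rm(ii)] $\cN u\in L^1$;
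\item[\rm(iii)] $\cS u\in L^1$;
\item[\rm(iv)] $u$ has a pointwise gradient $g\in L^1$;
\item[\rm(v)] $u=c+\sum_ka_k$ in $L^1$, with $c\in\R$, $a_k\in W^{1,2}$ and $\sum_k[a_k]<\infty$.
\end{enumerate}
In this case, with constants independent of $n$,
$$\|f\|_1+\|Rf\|_1\eqsim\|\cN u\|_1\eqsim\|\cS u\|_1\eqsim\inf\|g\|_1\eqsim\inf\sum_k[a_k].$$
\end{theorem}

The proof needs three lemmas. In the first one, the Whitney covering of $\{a\ne0\}$ is replaced by the decomposition of an open subset of a circle into arcs.

\begin{lemma}\label{lem:circle}
For all $a\in W^{1,2}$ we have $\|\cN a\|_1\lesssim[a]$.
\end{lemma}

\begin{proof}
For smooth cylindrical $a$ we have $a_{x,z}'(\theta)=\nabla a(x_\theta)\cdot z_\theta$. Hence, for $1\le p\le2$,
\begin{equation}\label{eq:der}
\iint\|a_{x,z}'\|_{L^p(\T)}^p\,d\g(x)\,d\g(z)=c_p\|\nabla a\|_p^p,
\end{equation}
where $c_p\le1$ is the $p$-th absolute moment of a standard Gaussian variable. By density, for $a\in W^{1,2}$ and almost all $(x,z)$, the function $a_{x,z}$ has a continuous representative $U\in W^{1,2}(\T)$, and \eqref{eq:der} remains true.

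The open set $O=\{U\ne0\}$ is either $\T$ or a disjoint union of arcs at whose endpoints $U$ vanishes. Thus $U'$ has mean zero on each component $I$ of $O$, and $U'=0$ almost everywhere outside $O$. By \eqref{eq:classical},
$$\|NU\|_{L^1(\T)}\lesssim\sum_I|I|^{1/2}\|U'\|_{L^2(I)}\le|O|^{1/2}\|U'\|_{L^2(\T)}.$$
The average of $|O|$ over $(x,z)$ equals $\g(\{a\ne0\})$. The lemma follows from \eqref{eq:rot}, \eqref{eq:der} and the Cauchy--Schwarz inequality.
\end{proof}

Next we use a maximal function of the type introduced by Calder\'on \cite{Ca}:
$$U^\sharp(\phi)=\sup_{0<r\le\pi/2}\frac1{r^2}\int_0^r|U(\phi+\theta)-U(\phi)|\,d\theta,\qquad u^\sharp(x)=\int(u_{x,z})^\sharp(0)\,d\g(z).$$

\begin{lemma}\label{lem:sharp}
For all $u\in L^1$, the function $20u^\sharp$ is a pointwise gradient of $u$, and $\|u^\sharp\|_1\lesssim\|\cN u\|_1$. If $u\in W^{1,2}$ and $1<p\le2$, then $\|u^\sharp\|_p\lesssim_p\|\nabla u\|_p$.
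\end{lemma}

\begin{proof}
Let $0<r=|x-y|<\infty$. Put $I=[\frac r2,r]$ if $r\le1$, and $I=[\frac\pi2-\frac1{2r},\frac\pi2]$ if $r>1$. For $\theta\in I$, the vector $k=(x-y)\cot\theta$ satisfies $|k|\le2$, and for all $z$ we have
$$x\cos\theta+z\sin\theta=y\cos\theta+(z+k)\sin\theta.$$
Therefore
$$|u(x)-u(y)|\le|u_{x,z}(\theta)-u(x)|+|u_{y,z+k}(\theta)-u(y)|.$$
Integrate this in $z$ against the minimum of $\g$ and its image under $z\mapsto z-k$. By the Cameron--Martin formula, the mass of this measure is the probability that a standard Gaussian variable exceeds $|k|/2$ in modulus, which is larger than $\frac14$. Hence
$$\frac14|u(x)-u(y)|\le\int|u_{x,z}(\theta)-u(x)|\,d\g(z)+\int|u_{y,z}(\theta)-u(y)|\,d\g(z).$$
For either choice of $I$, the average of $|U(\theta)-U(0)|$ over $\theta\in I$ is at most $5r\,U^\sharp(0)$. Averaging over $I$ proves the first assertion.

If $U$ is absolutely continuous, then $U^\sharp$ is dominated by the Hardy--Littlewood maximal function of $U'$. Together with Jensen's inequality, rotation invariance and \eqref{eq:der}, this gives the $L^p$-estimate.

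For the $L^1$-estimate it suffices to prove that $\|U^\sharp\|_{L^1(\T)}\lesssim\|NU\|_{L^1(\T)}$. By \eqref{eq:classical} and subadditivity, we may assume that $U$ vanishes outside an arc $I$ and that $|I|^{1/2}\|U'\|_2\le1$. The integral of $U^\sharp$ over $3I$ is $\lesssim1$ by the maximal theorem in $L^2$. Since $\|U\|_\infty\lesssim1$, outside $3I$ we have $U^\sharp(\phi)\lesssim|I|/\operatorname{dist}(\phi,I)^2$, and the integral of this function is $\lesssim1$ as well.
\end{proof}

The third lemma is the usual Lipschitz truncation, as in \cite{Ha}.

\begin{lemma}\label{lem:lip}
Let $g$ be a pointwise gradient of $u$ with $\|g\|_1\le1$. Put $\e_1=1$ and $\e_k=\g(\{g>2^k\})+4^{-k}$ for $k\ge2$. Then $\sum_k2^k\e_k\lesssim1$, and $u=c+\sum_{k\ge1}a_k$ in $L^1$, where $a_k\in W^{1,2}$ and
$$|\nabla a_k|\le6\cdot2^k,\qquad\g(\{a_k\ne0\})\le\e_k,\qquad\|a_k\|_1+[a_k]\lesssim2^k\e_k.$$
If $n<\infty$, then $a_k$ is Lipschitz with constant at most $6\cdot2^k$.
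\end{lemma}

\begin{proof}
The bound on $\sum_k2^k\e_k$ is the layer cake formula. By Lusin's theorem there are increasing compact sets $K_k\subseteq\{g\le2^k\}$, $k\ge2$, on which $u$ is continuous and which satisfy $\g(\complement K_k)\le\e_k\le\frac12$. Put
$$u_k(x)=\inf_{y\in K_k}\big(u(y)+2^{k+1}|x-y|\big).$$
This function is lower semicontinuous and agrees with $u$ on $K_k$. It is finite and $2^{k+1}$-Lipschitz with respect to $|\cdot|$ on the set $K_k+H$, which has full measure by the zero--one law. By Rademacher's theorem (for $n=\infty$, see \cite{ES} and \cite[Section 5.11]{Bo}), we have $u_k\in W^{1,2}$ and $|\nabla u_k|\le2^{k+1}$.

Let $c=\bar u_2$, $a_1=u_2-c$ and $a_k=u_{k+1}-u_k$ for $k\ge2$. For $k\ge2$, the function $a_k$ vanishes on $K_k$. Hence $\bar a_k^2\le\frac12\|a_k\|_2^2$, and (F1) gives $\|a_k\|_2^2\le2\|\nabla a_k\|_2^2$. The last inequality holds for $k=1$ too. Thus
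$$\|a_k\|_1\le\sqrt2\,[a_k]\le6\sqrt2\cdot2^k\e_k.$$
The series therefore converges in $L^1$, and its sum is $u-c$ because $u_k\to u$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Each implication below comes with the corresponding estimate.

The equivalence of (ii) and (iii) follows from \eqref{eq:classical} and \eqref{eq:rot}. Lemma \ref{lem:sharp} shows that (ii) implies (iv), and Lemma \ref{lem:lip} shows that (iv) implies (v). By Lemma \ref{lem:atom} and the closedness of $\nabla$ and $\La$ in $L^1$, (v) implies (i).

It remains to show that (i) implies (ii). We approximate $u\in\W$ by functions to which Theorem \ref{thm:dec} applies. If $\Phi:\R\to\R$ is convex and $1$-Lipschitz, Jensen's inequality gives
$$\Phi(u)-P_t\Phi(u)\le\Phi(u)-\Phi(P_tu)\le|u-P_tu|.$$
The left-hand side has mean zero, so
$$\|\Phi(u)-P_t\Phi(u)\|_1\le2\|u-P_tu\|_1\le2t\|\La u\|_1.$$
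For $k\ge1$ let $\tau_k=(u+k)^+-(u-k)^+-k$ be the truncation of $u$ at height $k$, and put
$$u^{(k)}=k\int_0^{1/k}P_t\tau_k\,dt.$$
Then $u^{(k)}\in W^{1,2}$, and $\La u^{(k)}=k(\tau_k-P_{1/k}\tau_k)$ is bounded. The estimate just proved gives $\|\La u^{(k)}\|_1\le4\|\La u\|_1$, while (F2) and (F3) give $\|\nabla u^{(k)}\|_1\le\|\nabla u\|_1$. Since $\cN$ is subadditive and vanishes on constants, Theorem \ref{thm:dec} and Lemma \ref{lem:circle} yield
$$\|\cN u^{(k)}\|_1\lesssim\|u\|_\W.$$
Finally, $u^{(k)}\to u$ in $L^1$. Along a subsequence, $u^{(k)}_{x,z}\to u_{x,z}$ in $L^1(\T)$ for almost all $(x,z)$, and then the Poisson integrals and their derivatives converge pointwise in the disc. Fatou's lemma gives $\|\cN u\|_1\lesssim\|u\|_\W$.
\end{proof}

As a first application we estimate the Poisson maximal function and the Littlewood--Paley function,
$$P^*f=\sup_{t>0}|P_tf|,\qquad Gf=\Big(\int_0^\infty|t\,\partial_tP_tf|^2\,\frac{dt}t\Big)^{1/2}.$$

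\begin{theorem}[Poisson estimates]\label{thm:poisson}
For all $f\in H^1_R(\g)$ we have
$$\|P^*f\|_1+\|Gf\|_1\lesssim\|f\|_1+\|Rf\|_1.$$
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main} and Lemma \ref{lem:atom}, we have $f=\bar f+\sum_k\La a_k$ in $L^1$ with $\sum_k[a_k]\lesssim\|f\|_{H^1_R}$. Both operators are subadditive along series converging in $L^1$, so it suffices to consider $f=\La a$ with $a\in W^{1,2}$.

The operator $P^*$ is bounded on $L^2$ by Stein's maximal theorem \cite[Chapter III]{St}, and $G$ is bounded on $L^2$ by the spectral theorem. Both bounds are absolute. Hence the integral of $P^*f+Gf$ over $E=\{a\ne0\}$ is $\lesssim[a]$.

We have $\partial_t\eta_t(s)=s^{-3/2}\kappa(t/\sqrt s)$, where $\kappa(r)=(4\pi)^{-1/2}(1-r^2/2)e^{-r^2/4}$. Therefore
$$P_tf=-\int_0^\infty s^{-3/2}\kappa(t/\sqrt s)\,T_sa\,ds.$$
The function $\kappa$ is bounded and $r\kappa'(r)$ belongs to $L^2(dr/r)$. By Minkowski's inequality, $P^*f+Gf\lesssim a^\flat$. Lemma \ref{lem:atom} now bounds the integral over $\complement E$.
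\end{proof}

The second application shows that $H^1_R(\g)$ is an endpoint of the $L^p$ scale. Note that $L^2\subseteq H^1_R(\g)$.

\begin{theorem}[Interpolation]
Let $\mathsf T$ be a sublinear operator on $L^2$ such that $\|\mathsf Tf\|_2\le\|f\|_2$ and $\|\mathsf Tf\|_1\le\|f\|_{H^1_R}$ for all $f\in L^2$. Then $\|\mathsf Tf\|_p\lesssim_p\|f\|_p$ for all $1<p<2$ and $f\in L^2$.
\end{theorem}

\begin{proof}
We may assume that $f=\La u$ with $u\in W^{1,2}$. By Lemma \ref{lem:sharp} and (F4), $u$ has a pointwise gradient $g$ with $\|g\|_p\lesssim_p\|f\|_p$. It therefore suffices to prove that $\|\mathsf Tf\|_p\lesssim_p1$ when $\|g\|_p\le1$.

Take $a_i$ and $\e_i$ from Lemma \ref{lem:lip} and put $c_i=2^{ip}\e_i$, so that $\sum_ic_i\lesssim_p1$. For $k\ge1$, split $f$ into $\sum_{i\le k}\La a_i$ and $\sum_{i>k}\La a_i$. The first part has $L^2$-norm $\lesssim\sum_{i\le k}2^i\e_i^{1/2}$, and the second has $H^1_R$-norm $\lesssim\sum_{i>k}2^i\e_i$. By Chebyshev's inequality,
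$$2^{kp}\g(\{|\mathsf Tf|>2^k\})\lesssim\Big(\sum_{i\le k}2^{(i-k)(1-p/2)}c_i^{1/2}\Big)^2+\sum_{i>k}2^{(k-i)(p-1)}c_i.$$
By Young's convolution inequality, the sum of the right-hand side over $k$ is $\lesssim_p1$.
\end{proof}

\section{Admissible balls and cones}

In this section $n$ is finite and $m(x)=\min\{1,1/|x|\}$. Following \cite{MM}, a ball $B(x,r)$ is called \emph{admissible} if $r\le m(x)$. If the constants are allowed to depend on $n$, the atoms can be built from such balls.

\begin{theorem}[Admissible atoms]
A function $f\in L^1$ belongs to $H^1_R(\g)$ if and only if
$$f=\bar f+\sum_iL^{1/2}b_i\quad\text{in }L^1,$$
where each $b_i$ is a Lipschitz function vanishing outside an admissible ball $B_i$ and $\sum_i\Lip(b_i)\g(B_i)<\infty$. Moreover,
$$\|f\|_{H^1_R}\eqsim_n|\bar f|+\inf\sum_i\Lip(b_i)\g(B_i).$$
\end{theorem}

\begin{proof}
We have $[b_i]\le\Lip(b_i)\g(B_i)$ and, by (F1), $\|b_i-\bar b_i\|_1\le2\|b_i\|_1\lesssim_n[b_i]$; here we use that $\g(B_i)$ is bounded away from $1$. Thus the condition is sufficient, by Lemma \ref{lem:atom} and the closedness of $\nabla$ and $\La$.

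For the converse, by Theorem \ref{thm:main} and Lemma \ref{lem:lip} it suffices to consider a function $a$ with Lipschitz constant $\ell$, to put $O=\{a\ne0\}$, and to write $a=\sum_ib_i$ in $L^1$ with
$$\sum_i\Lip(b_i)\g(B_i)\lesssim_n\ell\,\g(O)+\|a\|_1.$$
We use a Whitney covering at admissible scale, in the spirit of \cite{MNP1}. The function
$$\rho(x)=\tfrac1{10}\min\{\operatorname{dist}(x,\complement O),m(x)\}$$
is $\frac1{10}$-Lipschitz. Choose a maximal family of disjoint balls $B(x_i,\rho(x_i)/3)$ with $x_i\in O$. The balls $B(x_i,\rho(x_i))$ cover $O$. The balls $B_i=B(x_i,2\rho(x_i))$ are admissible and contained in $O$, their overlap is bounded in terms of $n$, and $\rho\eqsim\rho(x_i)$ on $B_i$. Take a partition of unity $(\chi_i)$ on $O$ subordinate to $(B_i)$ with $\Lip(\chi_i)\lesssim_n1/\rho(x_i)$, and put $b_i=\chi_ia$. Since $|a(x)|\le\ell\operatorname{dist}(x,\complement O)$, for every $x\in B_i$ we have
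$$\Lip(b_i)\lesssim_n\ell+\frac{|a(x)|}{\rho(x)}\lesssim\ell+\frac{|a(x)|}{m(x)}.$$
Hence
$$\sum_i\Lip(b_i)\g(B_i)\lesssim_n\ell\,\g(O)+\int(1+|x|)|a|\,d\g.$$
Finally, integration by parts with the vector field $v=x/\sqrt{1+|x|^2}$ gives
$$\int|a|\,(x\cdot v-\operatorname{div}v)\,d\g=\int\nabla|a|\cdot v\,d\g\le\ell\,\g(O),$$
and $x\cdot v-\operatorname{div}v\ge|x|-1-n$.
\end{proof}

We end by showing that $\cN$ cannot be replaced in Theorem \ref{thm:main} by either of two natural maximal functions of $f$. The first is $P^*f$. The second is the maximal function over admissible cones studied in \cite{MNP2,Po},
$$T^*_\alpha f(x)=\sup\big\{|T_{t^2}f(x')|:\ |x-x'|<\alpha t,\ t<\alpha m(x)\big\},\qquad\alpha>0.$$

\begin{theorem}[Counterexamples]\label{thm:counter}
Let $n\ge1$, $\alpha>0$ and $|y|\ge2$, and put $e_y(x)=\exp(x\cdot y-\frac12|y|^2)$. Then
$$\|Re_y\|_1\ge|y|,\qquad\|T^*_\alpha e_y\|_1\lesssim_{\alpha,n}1,\qquad\|P^*e_y\|_1\lesssim\log|y|.$$
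Moreover, there are $f_k\in C_{\rm c}^\infty(\R^n)$ with $\sup_k\|T_\alpha^*f_k\|_1<\infty$ and $\|Rf_k\|_1\to\infty$.
\end{theorem}

\begin{proof}
The coordinate functions satisfy $\La x_j=x_j$. Integration by parts therefore gives, for $f\in L^2$,
\begin{equation}\label{eq:moment}
\int Rf\,d\g=\int x\,\La^{-1}(f-\bar f)\,d\g=\int xf\,d\g.
\end{equation}
For $f=e_y$ the right-hand side equals $y$, which proves the first estimate.

Let $\varrho$ be the density of $\g$. We have $T_se_y=e_{e^{-s}y}$ and $e_y(x)\varrho(x)=\varrho(x-y)$. If $|x-x'|<\alpha t$ and $t<\alpha m(x)$, then $\varrho(x)\lesssim_\alpha\varrho(x')$ and
$$|x'-e^{-t^2}y|\ge e^{-t^2}|x-y|-t^2|x|-|x-x'|\ge e^{-\alpha^2}|x-y|-2\alpha^2.$$
Hence $T^*_\alpha e_y(x)\varrho(x)\lesssim_{\alpha,n}e^{-c|x-y|^2}$ for some $c=c(\alpha)>0$, and the second estimate follows.

For the third, let $f=e_y-1$. From $\|e_y-e_{y'}\|_1\le\min\{2,|y-y'|\}$ we obtain $\|P_tf\|_1\le\min\{2,e^{-t}|y|\}$ and
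$$\|\La f\|_1\lesssim\int_0^\infty s^{-3/2}\min\{2,s|y|\}\,ds\lesssim|y|^{1/2}.$$
Therefore
$$\|P^*f\|_1\le\int_0^\infty\|\partial_tP_tf\|_1\,dt\lesssim\int_0^\infty\min\big\{|y|^{1/2},\,t^{-1},\,t^{-1}e^{-t/2}|y|\big\}\,dt\lesssim\log|y|.$$

Finally, let $|y_k|\to\infty$ and $f_k=\chi_ke_{y_k}$, where $\chi_k\in C_{\rm c}^\infty(\R^n)$ takes values in $[0,1]$ and equals $1$ on a sufficiently large ball. Then $T^*_\alpha f_k\le T^*_\alpha e_{y_k}$, while \eqref{eq:moment} gives $\|Rf_k\|_1\ge|y_k|-1$.
\end{proof}

By \cite[Theorem 1.1]{MNP2}, the conical square functions over admissible cones are controlled in $L^1$ by $T^*_\alpha$ for a suitable $\alpha$. The normalisation of $\g$ used in \cite{Po} differs from ours by a dilation, which affects only $\alpha$. Thus $R$ is unbounded from the space $h^1(\g)$ of \cite{Po} to $L^1(\g)$ in every dimension. This has no bearing on the main theorem of that paper, the equivalence of the maximal and quadratic norms on $h^1(\g)$.

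\begin{thebibliography}{99}

\bibitem{ABT} L. Ambrosio, E. Bru\`e and D. Trevisan, Lusin type approximation of Sobolev by Lipschitz functions, in Gaussian and $RCD(K,\infty)$ spaces, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{35} (2018), 1689--1706.

\bibitem{Bo} V.I. Bogachev, \emph{Gaussian measures}, Math. Surveys Monogr. 62, Amer. Math. Soc., 1998.

\bibitem{Br} T. Bruno, Endpoint results for the Riesz transform of the Ornstein--Uhlenbeck operator, \emph{J. Fourier Anal. Appl.} \textbf{25} (2019), 1609--1631.

\bibitem{BGS} D.L. Burkholder, R.F. Gundy and M.L. Silverstein, A maximal function characterization of the class $H^p$, \emph{Trans. Amer. Math. Soc.} \textbf{157} (1971), 137--153.

\bibitem{Ca} A.P. Calder\'on, Estimates for singular integral operators in terms of maximal functions, \emph{Studia Math.} \textbf{44} (1972), 563--582.

\bibitem{CW} R.R. Coifman and G. Weiss, Extensions of Hardy spaces and their use in analysis, \emph{Bull. Amer. Math. Soc.} \textbf{83} (1977), 569--645.

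\bibitem{ES} O. Enchev and D.W. Stroock, Rademacher's theorem for Wiener functionals, \emph{Ann. Probab.} \textbf{21} (1993), 25--33.

\bibitem{FS} C. Fefferman and E.M. Stein, $H^p$ spaces of several variables, \emph{Acta Math.} \textbf{129} (1972), 137--193.

\bibitem{GM} C.E. Guti\'errez and J. Manfredi, A direct obstacle proof of a dimension-free weak-type $(1,1)$ bound for the Gaussian Riesz transforms, arXiv:2610.26478.

\bibitem{Ha} P. Haj{\l}asz, Sobolev spaces on an arbitrary metric space, \emph{Potential Anal.} \textbf{5} (1996), 403--415.

\bibitem{KS} P. Koskela and E. Saksman, Pointwise characterizations of Hardy--Sobolev functions, \emph{Math. Res. Lett.} \textbf{15} (2008), 727--744.

\bibitem{MNP1} J. Maas, J. van Neerven and P. Portal, Whitney coverings and the tent spaces $T^{1,q}(\gamma)$ for the Gaussian measure, \emph{Ark. Mat.} \textbf{50} (2012), 379--395.

\bibitem{MNP2} J. Maas, J. van Neerven and P. Portal, Conical square functions and non-tangential maximal functions with respect to the Gaussian measure, \emph{Publ. Mat.} \textbf{55} (2011), 313--341.

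\bibitem{MMVV} A. Martini, S. Meda, M. Vallarino and G. Veronelli, Inclusions and noninclusions of Hardy type spaces on certain nondoubling manifolds, \emph{J. Funct. Anal.} \textbf{286} (2024).

\bibitem{MM} G. Mauceri and S. Meda, $BMO$ and $H^1$ for the Ornstein--Uhlenbeck operator, \emph{J. Funct. Anal.} \textbf{252} (2007), 278--313.

\bibitem{MMS} G. Mauceri, S. Meda and P. Sj\"ogren, Endpoint estimates for first-order Riesz transforms associated to the Ornstein--Uhlenbeck operator, \emph{Rev. Mat. Iberoam.} \textbf{28} (2012), 77--91.

\bibitem{Me} P.-A. Meyer, Transformations de Riesz pour les lois gaussiennes, \emph{S\'eminaire de Probabilit\'es XVIII}, Lecture Notes in Math. 1059, Springer, 1984, 179--193.

\bibitem{OSS} Y. Ouyang, D. Spector and C.B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$, arXiv:2608.18068.

\bibitem{Pi} G. Pisier, Riesz transforms: a simpler analytic proof of P.A. Meyer's inequality, \emph{S\'eminaire de Probabilit\'es XXII}, Lecture Notes in Math. 1321, Springer, 1988, 485--501.

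\bibitem{Po} P. Portal, Maximal and quadratic Gaussian Hardy spaces, \emph{Rev. Mat. Iberoam.} \textbf{30} (2014), 79--108.

\bibitem{St} E.M. Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Ann. of Math. Stud. 63, Princeton Univ. Press, 1970.

\bibitem{SW} E.M. Stein and G. Weiss, On the theory of harmonic functions of several variables I, \emph{Acta Math.} \textbf{103} (1960), 25--62.

\end{thebibliography}

\end{document}
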